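\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}
\begin{document}
\title{On conical singularities of area-minimizing currents in codimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Area-minimizing integral currents of codimension two are conjectured to be smooth for generic metrics. We prove that, in every dimension, they generically have no conical singular point: near no point is such a current an almost isometric copy of $\cC\times\R^k$, with $\cC$ a non-flat cone over a smooth link. The singularities need not be isolated, and nothing is assumed about the rest of the singular set. In arbitrary codimension we show that, generically, the cross-section $\cC$ at a conical singular point has dimension at least three and its link attains Simons' lower bound for the Morse index. The conjecture remains open for singularities that are not conical.
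\end{abstract}

\tableofcontents

\section{Introduction}

Every integral homology class of a closed Riemannian manifold $(X^{n+c},g)$ contains an $n$-dimensional integral cycle of least mass \cite{FF60}, which we call a \textit{minimizer}. It is smooth outside a closed set of dimension at most $n-2$ \cite{Alm00}. Yau \cite[Problem 108]{Y82} and White \cite[Problem 5.16]{B86} asked whether the singular set disappears after a generic change of the metric. Throughout, \textit{generic} means outside a countable union of closed nowhere dense sets in the $C^\infty$ topology.

The answer is yes for $n=2$ \cite{Wh19}, and for $c=1$, $n\le10$ \cite{HS85,Sm93,CMSW25}. Liu \cite{L22} showed that it is no for most pairs $(n,c)$ with $c\ge3$, and recently that it is no for all $n\ge3$, $c\ge2$ if one uses coefficients mod $2$ \cite{L26}. For integral currents he conjectured that it is yes when $c\le2$. Codimension two is the case in which neither side has a method: the known persistent singularities are unavailable, and so is the maximum principle on which the results for hypersurfaces rest.

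\textbf{Example 1.} Area-minimizing cones of codimension two with an isolated singularity are plentiful. They include the cones over smooth complex projective hypersurfaces, the cones over most minimal products of three spheres \cite{La91}, and the subcones of Simons cones that Cui \cite{C25} obtained from FKM isoparametric polynomials. Cui presents such cones as test cases for Liu's conjecture.

In this paper we show that no cone with a smooth link, and no product of such a cone with a Euclidean space, survives a generic perturbation in codimension two.

\subsection{Conical singularities in codimension two}

A \textit{regular cone} $\cC\subset\R^{d+c}$, $d\ge2$, is the cone over a closed, embedded, oriented minimal submanifold $\Sigma^{d-1}$ of the unit sphere, other than a single great sphere. The link $\Sigma$ may be disconnected, and each component carries a positive integer multiplicity.

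\textbf{Definition 1.1.} \textit{A point $p$ is a conical singular point of $T$, with cross-section the regular cone $\cC$, if the following holds in some coordinates centered at $p$ in which $g(p)$ is Euclidean. For every $\eps>0$ there is a map $\Phi$ of $\R^{n+c}$ with $\Phi(0)=0$ and $\Lip(\Phi-\mathrm{id})\le\eps$ such that $T=\Phi_\#(\cC\times\R^k)$ near $p$. Here $k=n-d\geq 0$.}

This holds if $T$ is a $C^1$-diffeomorphic image of its tangent cone $\cC\times\R^k$. It also allows the cross-section to vary along the singular set. The cone $\cC$ is necessarily area-minimizing.

\textbf{Theorem A.} \textit{Let $X$ be a closed manifold of dimension $n+2$. For a generic metric on $X$, no $n$-dimensional minimizer has a conical singular point.}

\textbf{Corollary 1.2.} \textit{For a generic metric on $X^{n+2}$, every $n$-dimensional minimizer $T$ has the following properties.}
\begin{enumerate}
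\item[(i)] \textit{No tangent cone of $T$ is a regular cone of multiplicity one.}
\item[(ii)] \textit{If, near each point of an open set, $T$ is the image of a tangent cone at that point under a $C^1$ diffeomorphism tangent to the identity, then $T$ is smooth in that set. Nothing is assumed about the links of these cones.}
\item[(iii)] \textit{If $n=3$, then $T$ is smooth near every point of density less than $2$.}
\end{enumerate}

\textbf{Remark 1.3.} \textit{We do not prove Liu's conjecture in full. Theorem A says nothing about branch points, or about points at which smooth necks accumulate, and it does not exclude that a conical singularity breaks up into singularities of these kinds. It does show that a counterexample must be non-conical at every singular point for generic metrics in an open set.}

\subsection{Rigid cones and discussions}

By Simons \cite{S68}, the link of a regular cone in $\R^{d+c}$ has Morse index at least $d+c$, because of translations. We call the cone \textit{rigid} if equality holds. Theorem A comes from a result valid in every codimension.

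\textbf{Theorem B.} \textit{For a generic metric on a closed manifold, the cross-section at every conical singular point of every minimizer is rigid and has dimension at least three.}

The closest earlier result is due to Carlotto, Li and Wang \cite{CLW24}. They obtain generic rigidity for stationary varifolds \textit{all} of whose singular points are isolated and have regular tangent cones of multiplicity one. Theorem B is restricted to minimizers. In return it treats singular sets of positive dimension, like the ones in Liu's constructions, and it applies at one conical point whatever happens elsewhere.

Bernstein and Ketover \cite{BK26} proved that a connected oriented link of codimension two can attain Simons' bound only if its cone is complex for an orthogonal complex structure. Proposition 2.1 contains a short proof of this for embedded links, and then excludes the complex case.

\textbf{The response to a small force.} Suppose that a conical singularity is present for an open set of metrics. We change the metric conformally near the singular set, at a tiny scale, so as to push the current along an unstable mode of the cone that is not a translation. A minimizer must move \textit{with} the force, by comparison of masses. On the other hand, if the singularity survives, the displacement has to agree with a translation along the singular set. This determines its component in the chosen mode, and that component moves \textit{against} the force (Lemma 2.2).

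Two estimates justify the linearization. One is a H\"older estimate for the difference of two conical minimizers, proved by scaling in the manner of Simon \cite{Si97}. The other prevents the uncontrolled part of the current from overwhelming the force. For this we pin the current by a conformal factor vanishing on its support, a device used for hypersurfaces by Smale \cite{Sm93}. The idea that a persistent singularity produces Jacobi fields of restricted growth comes from \cite{LW22,CLW24}.

\textbf{Organization of the paper.} Sect.~2 contains the linear theory. Sect.~3 contains the two estimates and the proof of Theorem B. Theorem A and its corollary are proved in Sect.~4, and Sect.~5 lists some questions. The Appendix recalls the known rigid cones.

\textbf{Notation.} We write $\bC=\cC\times\R^k$ and $z=(x,y)\in\R^{d+c}\times\R^k$. The \textit{spine} is $\{x=0\}$, and $U_R=\{|x|<R,\ |y|<R\}$. A superscript $\perp$ denotes projection onto the normal space of the cone. Integrals over $\Sigma$ and $\bC$ include the multiplicities. The Euclidean metric is $g_e$, and $K$ is a large constant that may change from line to line.

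\section{Jacobi fields on cones}

\subsection{Rigid cones in codimension two}

Let $A$ be the second fundamental form of $\Sigma$ in the sphere. For normal fields $V$ put
$$
\mathcal LV=\Delta^\perp V+\sum_{i,j}\langle A_{ij},V\rangle A_{ij},\qquad Q(V)=-\int_\Sigma\langle \mathcal LV,V\rangle .
$$
With $r=|x|$, the Jacobi operator of $\bC$ is
\begin{equation}\label{L}
L=\partial_r^2+\frac{d-1}{r}\partial_r+\frac1{r^2}\mathcal L+\Delta_y .
\end{equation}
If $-\mathcal L\phi=\lambda\phi$, then $r^\mu\phi$ is a Jacobi field exactly when $\lambda=\mu(\mu+d-2)$. The index of $\Sigma$ is the number of eigenvalues $\lambda<d-1$. If $\cC$ is area-minimizing, then all eigenvalues satisfy $\lambda\ge-(d-2)^2/4$.

The space $E=\{e^\perp:e\in\R^{d+c}\}$ lies in $\ker\mathcal L$. The map $e\mapsto e^\perp$ is injective, since a translation-invariant cone with a smooth link is a plane. Thus $\cC$ is rigid exactly when the eigensections with $\lambda<d-1$ span $E$.

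For $d=2$ the link consists of $j\ge2$ disjoint great circles, so $c\ge2$, and its index is $jc$. Hence \textit{the only rigid two-dimensional cones are pairs of planes in $\R^4$}.

\textbf{Proposition 2.1.} \textit{If $c=2$ and $d\ge3$, then $-\mathcal L$ has an eigensection orthogonal to $E$ with eigenvalue $\lambda\le0$. In particular $\cC$ is not rigid.}

\textbf{Proof:} Otherwise $Q\ge0$, with null space exactly $E$. Let $J$ be the rotation by $\pi/2$ in the oriented normal planes. It is parallel. (Testing stability with rotated fields is a classical idea, cf.\ \cite{Mi84}.) We have $\nabla^\perp_Ye^\perp=-A(Y,e^T)$. So for an orthonormal basis $e_i$ of $\R^{d+2}$,
$$
\sum_iQ(Je_i^\perp)=\int_\Sigma\left(|A|^2-|A|^2\right)=0 .
$$
Hence $Je^\perp=(Ie)^\perp$ for a linear map $I$, and $I^2=-1$ by injectivity.

Every tangent space of $\cC$ is $I$-invariant. So $\cC\setminus\{0\}$ is a complex hypersurface of $(\R^{d+2},I)\cong\mathbb C^m$, where $m\ge3$, and it is invariant under complex dilations. By Chow's theorem its support is $\{P=0\}$, where $P$ is a homogeneous polynomial of degree $\delta\ge2$ whose derivatives $P_j=\partial P/\partial z_j$ have no common zero except the origin.

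We do not yet know that $I$ is orthogonal. Extend the Euclidean product complex-bilinearly and put $\beta_{jl}=\nabla z_j\cdot\nabla z_l$. On normal vectors $dP\circ J=i\,dP$, so $\nabla P\cdot\nabla P=0$ on $\cC$. Thus
$$
\nabla P\cdot \nabla P=\sum_{j,l}\beta_{jl}P_jP_l=RP
$$
for a homogeneous polynomial $R$. By Euler's identity,
$$
\sum_j\Big(\sum_l\beta_{jl}P_l-\delta^{-1}Rz_j\Big)P_j=0 .
$$
The $P_j$ form a regular sequence, so all relations among them are generated by the Koszul relations. By degree, there is a constant skew matrix $\omega$ with
\begin{equation}\label{kos}
\sum_l(\beta_{jl}-\omega_{jl})P_l=\delta^{-1}Rz_j,\qquad 1\le j\le m .
\end{equation}

Suppose $R\ne0$. The right sides of \eqref{kos} are linearly independent, so $\beta-\omega$ is invertible and $R$ divides every $P_l$. Hence $R$ is constant and $\delta=2$. Differentiating \eqref{kos} in $z_j$ and summing gives $\Delta P=mR/2$. But $\cC$ is minimal and $P$ vanishes on it, so there $\Delta P$ equals the trace of $D^2P$ over the normal plane:
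$$
\Delta P=\frac{2D^2P(\nabla P,\overline{\nabla P})}{|\nabla P|^2}
=\frac{\overline{\nabla P}\cdot\nabla(RP)}{|\nabla P|^2}=R .
$$
This gives $m=2$, a contradiction.

So $R=0$. Since the $P_l$ are linearly independent, \eqref{kos} gives $\beta=\omega$, hence $\beta=0$, and $I$ is orthogonal. Let $h\neq0$ be a homogeneous complex polynomial of degree $\delta-2$. The hypersurfaces $\{P=\tau h\}$ are minimal. Their derivative at $\tau=0$ is a nonzero Jacobi field on $\cC$ of homogeneity $-1$. The corresponding eigenvalue is $3-d<0$, which contradicts $Q\ge0$. $\Box$

\subsection{Jacobi fields that are translations along the spine}

From now on $\cC$ is an area-minimizing regular cone of any codimension. Fix $\sigma\in(0,1)$ so close to $1$ that no eigenvalue of $-\mathcal L$ lies in $[\lambda_\sigma,d-1)$, where $\lambda_\sigma=\sigma(\sigma+d-2)$. Put
$$
\mathcal P_\lambda=\partial_r^2+\frac{d-1}r\partial_r-\frac\lambda{r^2}.
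$$

\textbf{Lemma 2.2.} \textit{Let $\lambda$ be an eigenvalue of $-\mathcal L$, let $0\le\chi\in C_c^\infty(0,\infty)$, and let $\zeta\in C_c^\infty(\R^k)$, with $\zeta=1$ if $k=0$. Suppose that on $(0,\infty)\times\R^k$}
$$
(\mathcal P_\lambda+\Delta_y)W=-\chi(r)\zeta(y),\qquad |W|\le Kr^\sigma .
$$
\textit{(1) If $\chi=0$, then $W=0$.}

\textit{(2) If $\lambda<\lambda_\sigma$ and $\chi,\zeta$ are nonzero, then $\int\chi\zeta W\,r^{d-1}\,dr\,dy<0$.}

\textbf{Proof:} First let $\lambda>\lambda_\sigma$ and $\chi=0$. The bounded function $Z=r^{-\sigma}W$ solves
$$
r^2(Z_{rr}+\Delta_yZ)+(d-1+2\sigma)rZ_r=(\lambda-\lambda_\sigma)Z .
$$
This equation is invariant under dilations and $y$-translations. If $Z\neq0$, use them to move a maximizing sequence of $|Z|$ to $(1,0)$. Up to sign, the limit is a solution with a positive interior maximum, which is impossible.

Now let $\lambda<\lambda_\sigma$. The roots of $\mu(\mu+d-2)=\lambda$ are real and satisfy $\mu_-\le\mu_+<\sigma$. Define
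$$
\mathcal Kh(r)=\int_0^r\frac{(r/s)^{\mu_+}-(r/s)^{\mu_-}}{\mu_+-\mu_-}\,s\,h(s)\,ds ,
$$
where the quotient means $(r/s)^{\mu_+}\log(r/s)$ if the roots coincide. The kernel is positive, $\mathcal P_\lambda\mathcal Kh=h$, and $\mathcal K^jr^\sigma\le r^{\sigma+2j}/(4^j(j!)^2)$.

Convolve in $y$ with a Schwartz function $\varphi$ whose Fourier transform is even, nonnegative and compactly supported. By Bernstein's inequality, $W_\varphi=W*\varphi$ satisfies $|\Delta_y^jW_\varphi|\le K_\varphi^{j+1}r^\sigma$. No nonzero solution of $\mathcal P_\lambda h=0$ is $O(r^\sigma)$ at $r=0$. Therefore
$$
W_\varphi=\mathcal K\big(-\Delta_yW_\varphi-\chi\,\zeta*\varphi\big),
$$
and iteration gives
$$
W_\varphi=-\sum_{j\ge0}(\mathcal K^{j+1}\chi)(r)\,(-\Delta_y)^j(\zeta*\varphi)(y).
$$
Letting $\varphi$ approach the Dirac mass proves (1).

For (2), integrate the series against $\chi\zeta r^{d-1}$. By Plancherel's theorem every term contributes a nonpositive amount. Keeping only $j=0$ and letting $\varphi$ approach the Dirac mass, we get
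$$
\int\chi\zeta W\,r^{d-1}\le-\int\chi\,(\mathcal K\chi)\,r^{d-1}dr\int\zeta^2dy<0 .
$$
For $k=0$ the convolution is simply omitted. $\Box$

\textbf{Lemma 2.3.} \textit{Let $a:\R^k\to\R^{d+c}$ be continuous with $|a(y)|\le K|y|^\sigma$. Suppose $Lu=0$ on $\bC$ off the spine and $|u-a(y)^\perp|\le K|x|^\sigma$. Then $u=0$ and $a=0$.}

\textbf{Proof:} For an eigensection $\phi$ put $W(r,y)=\int_\Sigma\langle u(r\,\cdot,y),\phi\rangle$. If $\phi\perp E$, then $W=0$ by Lemma 2.2(1).

If $\phi\in E$, regard $W$ as a function on $\R^d\times\R^k$, radial in the first variable. It is continuous and is harmonic off a subspace of codimension $d\ge2$, hence harmonic everywhere. It grows sublinearly and vanishes at the origin, so $W=0$.

Thus $u=0$. Letting $x\to0$ gives $a(y)^\perp=0$, so $a=0$. $\Box$

\section{Conical singularities under a change of metric}

\subsection{Edges}

Fix a chart of $X$ whose range contains $\overline U_{10}$.

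\textbf{Definition 3.1.} \textit{A pair $(g,T)$, with $T$ a $g$-minimizer, is an $\eps$-edge modelled on $\cC$ if $\|g-g_e\|_{C^3(U_{10})}\le\eps$ and $T=\Phi_\#\bC$ in $U_{10}$, for some map $\Phi$ of $\R^{n+c}$ with $|\Phi(0)|\le\eps$ and $\Lip(\Phi-\mathrm{id})\le\eps$.}

We always take $\eps$ small in terms of $\cC$ and $k$. Let $M$ be the support of $T$. The image of the spine is a graph $\{q(y)=(s(y),y)\}$ with $|s(0)|+\Lip s\le K\eps$. Each slice of $M$ is a normal graph over a translate of $\cC$. That is, in $U_9$ the set $M$ consists of the points
\begin{equation}\label{par}
\big(s(y)+x+v(x,y),\,y\big),\qquad x\in\cC,\quad v(x,y)\perp T_x\cC,\quad |v|\le K\eps|x| .
\end{equation}
For a point $z=(x,y)$ of the chart put $\varrho(z)=|x-s(y)|$, so that $\dist(z,M)\le\varrho(z)$.

Where $\varrho>0$, the current $T$ is locally a multiple of a Lipschitz graph of small slope. By Allard's theorem \cite{All72} and Schauder estimates, $M$ is smooth there, with scale-invariant bounds of every order depending on $g$. Over any compact subset of $\bC$ off the spine, and for small $r$, the set $(M-q(y))/r$ is a normal graph whose $C^{2,1/2}$ norm tends to zero with $\eps$.

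Given a second edge $(g',T')$ in the same chart, with the same model, we put
$$
a=s'-s,\qquad w=v'-v .
$$

\textbf{Lemma 3.2.} \textit{Let $(g_i,T_i)$ and $(g_i',T_i')$ be $\eps_i$-edges with $\eps_i\to0$. Let $|y_i|\le5$, $r_i\to0$ and $0<\kappa_i=o(r_i)$, and set}
$$
\hat a_i(y)=\frac{a_i(y_i+r_iy)-a_i(y_i)}{\kappa_i},\qquad
\hat w_i(x,y)=\frac{w_i(r_ix,y_i+r_iy)}{\kappa_i}.
$$
\textit{Assume the following.}
\begin{enumerate}
\item[(a)] \textit{There is $K$ such that on each compact set, for large $i$, we have $|\hat w_i|\le K|x|^\sigma$ and the H\"older bound $[\hat a_i]_\sigma\le K$.}
\item[(b)] \textit{$r_ia_i(y_i)/\kappa_i\to0$.}
\item[(c)] \textit{$(r_i/\kappa_i)(g_i'-g_i)(q_i(y_i)+r_i\,\cdot)\to-\frac2nf^\circ g_e$ in $C^2_{\rm loc}$ off the spine.}
\end{enumerate}
\textit{Then, along a subsequence, $\hat a_i\to\hat a$ locally uniformly and $\hat w_i\to\hat w$ locally uniformly off the spine. The field $u=\hat w+\hat a^\perp$ satisfies}
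$$
Lu=-\nabla^\perp f^\circ,\qquad |u-\hat a^\perp|\le K|x|^\sigma .
$$

\textbf{Proof:} Over compact sets off the spine, write $\hat M_i=(M_i-q_i(y_i))/r_i$ and $\hat M_i'=(M_i'-q_i'(y_i))/r_i$ as normal graphs of $V_i$ and $V_i'$. Put
$$
u_i=(r_i/\kappa_i)(V_i'-V_i).
$$
By \eqref{par}, the points of $\hat M_i$ and $\hat M_i'$ with the same parameter $(x,y)$ differ by $(\kappa_i/r_i)(\hat w_i+\hat a_i)$. Both graphs tend to zero in $C^1$. So the value of $u_i$ under the first of these points is $\hat w_i+\hat a_i^\perp+o(1)$. In particular $u_i$ is locally bounded.

The two graphs are minimal for the metrics $g_i(q_i(y_i)+r_i\,\cdot)$ and $g_i'(q_i'(y_i)+r_i\,\cdot)$. Replacing $q_i'(y_i)$ by $q_i(y_i)$ in the second metric changes it by $O(|a_i(y_i)|)$ in $C^2$, and this is $o(\kappa_i/r_i)$ by (b).

Now subtract the two minimal surface systems. We obtain a linear elliptic system for $u_i$ whose coefficients converge to those of $L$. By (c), its right side is bounded in $C^{0,1/2}$ and converges to $-\nabla^\perp f^\circ$. Here we use that a submanifold which is stationary for the area element $1-\tau f^\circ$ has mean curvature vector $-\tau\nabla^\perp f^\circ+O(\tau^2)$. By Schauder estimates a subsequence of $u_i$ converges in $C^2_{\rm loc}$. The lemma follows, using Arzel\`a--Ascoli for $\hat a_i$. $\Box$

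\subsection{A H\"older estimate for the difference of two edges}

For two edges define
$$
D(y_0,\ell)=\sup_{|x|\le\ell,\ |y-y_0|\le\ell}\big(|a(y)|+|w(x,y)|\big),
$$
$$
G=\sup_{U_8}\ \varrho^{1-\sigma}\sum_{j=0}^2\varrho^j\,|\nabla^j(g'-g)| .
$$

\textbf{Proposition 3.3.} \textit{There are $\eps_0>0$ and $K$, depending only on $\cC$ and $k$, such that any two $\eps_0$-edges satisfy, for $|y_0|\le3$ and $0<\ell\le1$,}
$$
[a]_{\sigma,B_\ell(y_0)}+\sup_{|x|\le\ell,\ |y-y_0|\le\ell}\frac{|w|}{|x|^\sigma}\le K\big(\ell^{-\sigma}D(y_0,2\ell)+G\big).
$$

\textbf{Proof:} Let $h(x,y)=2\ell-\max\{|x|,|y-y_0|\}$. Let $H$ be the supremum, over the region $h>0$, of the two quotients
$$
h(x,y)^\sigma\frac{|w(x,y)|}{|x|^\sigma},\qquad
\min\{h(0,y),h(0,y')\}^\sigma\frac{|a(y)-a(y')|}{|y-y'|^\sigma}.
$$
It is finite, because $|w|\le K\eps|x|$ and $\Lip a\le K\eps$. It suffices to prove $H\le K(D+\ell^\sigma G)$, where $D=D(y_0,2\ell)$.

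If this fails, there is a sequence of examples with $\eps\to0$ and $(D+\ell^\sigma G)/H\to0$. We omit the index. Choose a quotient that is at least $H/2$. Let $h$ denote its weight, let $r=|x|$ or $r=|y-y'|$ accordingly, and put $\kappa=H(r/h)^\sigma$. The numerator of the chosen quotient is at least $\kappa/2$, so
$$
\kappa\le4D\qquad\text{and}\qquad\kappa\le K\eps r .
$$
The first inequality gives $r/h\to0$, and the second gives $\kappa=o(r)$.

Apply Lemma 3.2 at the chosen $y$. Since $r/h\to0$, the weight is asymptotically constant on the rescaled compact sets, which gives (a). Moreover
$$
\frac{r|a(y)|}\kappa\le\frac{2D}H\to0,\qquad \frac{r^\sigma G}\kappa\le\frac{2\ell^\sigma G}H\to0 .
$$
These give (b), and (c) with $f^\circ=0$. By Lemma 2.3, $\hat a=0$ and $\hat w=0$. But the chosen quotient gives $|\hat w|\ge1/2$ at some point with $|x|=1$, or $|\hat a|\ge1/2$ at some point with $|y|=1$. This is a contradiction. $\Box$

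\subsection{The response to a small force}

Fix a homology class as well as the chart. Let $\mathcal B(\cC,\eps)$ be the set of metrics $g$ having a minimizer $T$ in this class such that $(g,T)$ is an $\eps$-edge modelled on $\cC$. This set is closed. Indeed, minimizers for a convergent sequence of metrics subconverge to a minimizer in the same class, and the maps $\Phi$ subconverge locally uniformly.

In this subsection we suppose that $\mathcal B=\mathcal B(\cC,\eps)$ has an interior point $g_0$, and we let $(g_0,T)$ be a corresponding edge.

\textbf{Pinning.} There is a smooth function $\psi\ge0$, supported in $U_6$ and vanishing on $M$, such that
\begin{equation}\label{psi}
\psi\ge K^{-1}\exp(-K\varrho^{-1/4})\dist(\cdot,M)^2\quad\text{on }U_5 .
\end{equation}
To construct it, cover $U_5\cap\{\varrho>0\}$ by Whitney balls $B$ whose radii $r_B$ are comparable to a small multiple of $\varrho$. The scale-invariant bounds for $M$ give functions $\psi_B\ge0$ that are supported in $2B$, vanish on $M$, satisfy $|\nabla^j\psi_B|\le K_jr_B^{-j}$, and are at least $K^{-1}\dist(\cdot,M)^2$ on $B$. Take $\psi$ to be a positive multiple of $\sum_B\exp(-r_B^{-1/4})\psi_B$.

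We choose the multiple so small that $\|\psi\|_{C^2}\le\eps$ and
$$
g=(1+\psi)^{2/n}g_0
$$
is still interior to $\mathcal B$. The current $T$ also minimizes for $g$, so $(g,T)$ is an $\eps$-edge.

\textbf{The force.} For small $\ell>0$ put
\begin{equation}\label{scales}
\rho=\exp(-\ell^{-1/2}),\qquad t=\exp(-\ell^{-3/4}).
\end{equation}
Let $F$ be a smooth normal field on $\bC$ with compact support off the spine. Choose a smooth function $f^\circ$, compactly supported in a small tubular neighborhood of $\bC$ off the spine, such that $f^\circ=0$ and $\nabla f^\circ=F$ on $\bC$. Let $\Pi$ be the nearest-point projection to $\bC$. In this neighborhood $\hat M=(M-q(0))/\rho$ is the graph of a normal field $V$. Define
\begin{equation}\label{force}
\hat f(z)=f^\circ\big(z-V(\Pi z)\big),\qquad f(z)=\hat f\Big(\frac{z-q(0)}\rho\Big).
\end{equation}
Then $f=0$ on $M$, and $|\nabla^jf|\le K_j\rho^{-j}$. We allow $f^\circ$ to depend on $\ell$, within a fixed bounded subset of a finite-dimensional space.

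By \eqref{scales}, the metric
$$
g'=(1+\psi-tf)^{2/n}g_0
$$
tends to $g$ in $C^\infty$ as $\ell\to0$. So for small $\ell$ there is an $\eps$-edge $(g',T')$ with $T'$ homologous to $T$. For the edges $(g,T)$ and $(g',T')$ we have
\begin{equation}\label{G}
G\le Kt\rho^{1-\sigma},
\end{equation}
where $K$ does not depend on $g_0$, $T$ or $\ell$.

Let $\|T'\|$ be the mass measure with respect to $g_0$. From
$$
\mathbf M_{g'}(T')\le\mathbf M_{g'}(T)=\mathbf M_{g_0}(T)\le\mathbf M_{g_0}(T')
$$
we get
\begin{equation}\label{energy}
0\le\mathcal E:=\int\psi\,d\|T'\|\le t\int f\,d\|T'\| .
\end{equation}
This is the only information used about $T$ and $T'$ outside the chart.

\textbf{Proposition 3.4.} \textit{If $\ell$ is sufficiently small, then $D(0,1)\le t\rho^{1-\sigma}$.}

\textbf{Proof:} In this proof constants may depend on $g_0$, $T$ and $\psi$, but not on $\ell$. Constants that multiply $\eps$ depend only on $\cC$ and $k$. By Definition 3.1, the mass of $T'$ in a small ball of radius $\tau$ centered on $M'$ is comparable to $\tau^n$.

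\textit{Step 1: a crude bound.} Suppose that a point of $M'\cap U_4$ has distance at least $\ell^2$ from $M$. Applying \eqref{psi} on the ball of radius $\ell^2/2$ about it gives $\mathcal E\ge\exp(-K\ell^{-1/2})$. But \eqref{energy} gives $\mathcal E\le Kt$, which is smaller by \eqref{scales}. Hence
\begin{equation}\label{crude}
\dist(\cdot,M)\le\ell^2\quad\text{on }M'\cap U_4 .
\end{equation}

For a unit vector $e\in\R^{d+c}$, the set $\cC+e$ is not contained in $\cC$, since otherwise scaling would give $e^\perp=0$. By compactness, $\cC+e$ contains a point of norm at most $K_1$ at distance at least $K_1^{-1}$ from $\cC$, where $K_1=K_1(\cC)$. If $a(y)\ne0$, rescale by $|a(y)|$ about $q(y)$. On bounded sets, $M$ and $M'$ become $K\eps$-close to $\bC$ and $\bC+a(y)/|a(y)|$. So \eqref{crude} implies
\begin{equation}\label{crudea}
|a(y)|\le K\ell^2\quad\text{for }|y|\le3 .
\end{equation}

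\textit{Step 2: a doubling radius.} If $D(0,R+4\ell)>2D(0,R)$ for all $R\in[1,2]$, then $D(0,1)\le K2^{-1/(4\ell)}\le t\rho^{1-\sigma}$, and we are done. Otherwise fix $R\in[1,2]$ with
$$
D(0,R+4\ell)\le2D_0,\qquad D_0:=D(0,R).
$$
We assume $D_0>t\rho^{1-\sigma}$ and derive a contradiction. Let the supremum $D_0$ be attained at $(x_0,y_0)$. Proposition 3.3 and \eqref{G} give
\begin{equation}\label{near}
|w(x,y_0)|\le KD_0(|x|/\ell)^\sigma\quad\text{for }|x|\le\ell .
\end{equation}

\textit{Step 3: the difference is visible away from the singular set.} Choose $\gamma=\gamma(\cC)\in(0,1)$ with $\max_\Sigma|e^\perp|\ge\gamma|e|$ for all $e\in\R^{d+c}$. Choose $\eta\in(0,1)$ so that the constant in \eqref{near} satisfies $K\eta^\sigma\le\gamma/8$. We claim that there is $x_1\in\cC$ with
$$
\eta\ell\le|x_1|\le R,\qquad |w(x_1,y_0)+a(y_0)^\perp|\ge\gamma D_0/8 .
$$
If $|a(y_0)|\ge D_0/4$, take $x_1$ to maximize $|a(y_0)^\perp|$ on $\{|x|=\eta\ell\}$. Otherwise $|w(x_0,y_0)|\ge3D_0/4$. Then \eqref{near} forces $|x_0|\ge\eta\ell$, and we take $x_1=x_0$.

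Let $z_1\in M$ and $z_1'\in M'$ be the points with parameter $(x_1,y_0)$. They differ by $w+a$. This vector has length at most $D_0$, and by \eqref{par} and \eqref{crudea} also at most $K\eps|x_1|$ when $\ell$ is small. At this scale $M$ is a graph of slope at most $K\eps$ over $T_{x_1}\cC\times\R^k$. Therefore
$$
\dist(z_1',M)\ge\gamma D_0/16 ,
$$
and \eqref{crude} gives $D_0\le K\ell^2$.

\textit{Step 4: comparison of energies.} In a ball of radius $\ell/K$ about $z_1$ we have $g'=g$, since $\rho\ll\ell$. There $M$ and $M'$ are minimal graphs whose difference is at most $KD_0$, by Step 2. By interior estimates the gradient of the difference is at most $KD_0/\ell$. So $\dist(\cdot,M)\ge D_0/K$ on the part of $M'$ in a smaller ball of radius $\ell/K$ about $z_1'$. On that ball $\varrho\ge\ell/K$, and \eqref{psi} gives
$$
\mathcal E\ge\exp(-K\ell^{-1/4})\,D_0^2 .
$$
On the other hand, the points of $M'$ in the support of $f$ lie within $D(0,1)\le D_0$ of $M$. Hence $|f|\le KD_0/\rho$ on $M'$, and \eqref{energy} gives $\mathcal E\le Kt\rho^{n-1}D_0$. Since $n\ge2$,
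$$
D_0\le K\exp(K\ell^{-1/4})\rho^\sigma\cdot t\rho^{1-\sigma}.
$$
The first factor tends to zero by \eqref{scales}. This contradicts $D_0>t\rho^{1-\sigma}$. $\Box$

\subsection{The proof of Theorem B}

\textbf{Proposition 3.5.} \textit{Suppose that $\cC$ is not rigid, or is a pair of planes in $\R^4$. Then there is $\eps(\cC,k)>0$ such that $\mathcal B(\cC,\eps(\cC,k))$ has empty interior, for every chart and every homology class.}

\textbf{Proof:} Otherwise Sect.~3.3 applies along a sequence $\eps\to0$. We again omit the index. For each term we take $\ell\le\eps$ so small that Proposition 3.4 holds. The functions $f^\circ$ are specified below, and they converge along the sequence.

By Propositions 3.3 and 3.4 and by \eqref{G}, on $\{|x|,|y|\le1/2\}$ we have
$$
|a|\le t\rho^{1-\sigma},\qquad [a]_\sigma+\sup\frac{|w|}{|x|^\sigma}\le Kt\rho^{1-\sigma},
$$
with $K$ uniform along the sequence. So Lemma 3.2 applies at $y=0$ with $r=\rho$ and $\kappa=t\rho$. It gives
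\begin{equation}\label{limit}
\frac{V'-V}t\to u,\qquad Lu=-F,\qquad |u-\hat a^\perp|\le K|x|^\sigma .
\end{equation}

\textbf{Case (i): $\cC$ is not rigid.} There is an $L^2$-unit eigensection $\phi\perp E$ with eigenvalue $\lambda<\lambda_\sigma$. Take
$$
F=\chi(|x|)\,\zeta(y)\,\phi(x/|x|),
$$
with $\chi$ and $\zeta$ nonzero as in Lemma 2.2.

We first make the total force vanish exactly. Let $\hat\nu$ and $\hat\nu'$ be the $g_0$-mass measures of $T$ and $T'$, rescaled by $\rho$ about $q(0)$ and $q'(0)$ respectively. In \eqref{force} replace $F$ by $F+\chi\zeta^2e^\perp$, with $f^\circ$ affine in $e\in\R^{d+c}$. Since $\phi\perp E$, the affine map $e\mapsto\int\nabla_x\hat f\,d\hat\nu$ tends to the invertible linear map $e\mapsto\int_\bC\chi\zeta^2e^\perp$ as $\eps\to0$, uniformly in $\ell$. So we may choose $e\to0$ such that
\begin{equation}\label{balance}
\int\nabla_x\hat f\,d\hat\nu=0 .
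\end{equation}

Put $\alpha=(a(0)/\rho,0)$, so that $|\alpha|\le t\rho^{-\sigma}$. By \eqref{limit} and $|a(0)|\le t$, replacing $\hat\nu$ by $\hat\nu'$ in \eqref{balance} produces an error $O(t)$. Hence \eqref{energy} and Taylor's formula give
$$
0\le\frac1{t\rho^n}\int f\,d\|T'\|=\frac1t\int\hat f(z+\alpha)\,d\hat\nu'
=\frac1t\int\hat f\,d\hat\nu'+O\Big(|\alpha|+\frac{|\alpha|^2}t\Big).
$$
The error tends to zero by \eqref{scales}. The main term tends to $\int_\bC\langle F,u\rangle$ by \eqref{force} and \eqref{limit}. Thus
$$
\int_\bC\langle F,u\rangle\ge0 .
$$
However, $W=\int_\Sigma\langle u,\phi\rangle$ satisfies the hypotheses of Lemma 2.2(2), because $\phi\perp E$. That lemma says that the same integral is negative, a contradiction.

\textbf{Case (ii): $\cC$ consists of two planes $P_1,P_2\subset\R^4$.} Each sheet $\Phi_\#(P_j\times\R^k)$ is itself area-minimizing in the chart, and is smooth by Allard's theorem. The same is true of the sheets of $T'$. The bounds on $\hat a$ and $\hat w$ hold up to the spine, and $f$ vanishes near it. So the proof of Lemma 3.2 gives $C^2$ convergence in \eqref{limit} on each whole sheet. We obtain sublinearly growing normal fields $u_j$ on $P_j\times\R^k$ with $\Delta u_j=-F$.

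Morgan \cite{Mo82} proved that two transverse oriented planes in $\R^4$ form an area-minimizing current only if both are complex lines, with their complex orientations, for one orthogonal complex structure. For an oriented plane of codimension two, let $\xi$ be the complex vector whose real and imaginary parts form an oriented orthonormal basis of its normal plane. Morgan's condition implies
$$
\xi_1\cdot\xi_2=0
$$
for the complex-bilinear product.

This equation holds for the model, for the tangent planes of $T$ at $q(0)$, and for those of $T'$ at $q'(0)$. The metrics at the last two points differ by $O(|a(0)|)=o(t)$. Subtract the last two equations, divide by $t$ and pass to the limit. A normal displacement $u_j$ changes $\xi_j$ to first order by $-\nabla(u_j\cdot\xi_j)$, modulo $\xi_j$. We get
\begin{equation}\label{angle}
\nabla(u_1\cdot\xi_1)\cdot\xi_2+\nabla(u_2\cdot\xi_2)\cdot\xi_1=0\quad\text{at the origin}.
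\end{equation}

Since $P_1\ne P_2$, there is a unit vector $e\in P_1$ with $e\cdot\xi_2\ne0$. Let $\mathbf n$ be a unit normal of $P_1$. Take $F=0$ on the second sheet. On the first sheet take $F=b\,\mathbf n$, where $b\ge0$ is a nonzero bump function that is radial about $(e,0)$ and supported within distance $1/2$ of it.

By Liouville's theorem $u_2$ is constant, and $u_1$ is $\mathbf n$ times the Newtonian potential of $b$, up to a constant. The gradient of this potential at the origin is a nonzero multiple of $e$. So the left side of \eqref{angle} is a nonzero multiple of $(\mathbf n\cdot\xi_1)(e\cdot\xi_2)\ne0$, a contradiction. $\Box$

\textbf{Proof of Theorem B:} Fix $d$, $c$ and $k$. Consider the area-minimizing regular cones that are non-rigid or two-dimensional. By Sect.~2.1, Proposition 3.5 applies to all of them.

The space of their links, with orientations and multiplicities, is second countable in the smooth topology. So it contains a countable family $\cC_j$ such that every such cone equals $\Psi_\#\cC_j$ for some $j$ and some homogeneous map $\Psi$ with $\Lip(\Psi-\mathrm{id})\le\eps(\cC_j,k)/4$. Take also the countable family of charts obtained by composing a finite atlas with rational affine maps.

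Suppose that a $g$-minimizer $T$ has a conical singular point with such a cross-section. After a linear normalization and a large dilation of a chart of the atlas, $(g,T)$ is an $\eps(\cC_j,k)/2$-edge modelled on $\cC_j$. Approximating this affine map by a rational one, we find $g\in\mathcal B(\cC_j,\eps(\cC_j,k))$ for one of our charts. There are countably many dimensions, models, charts and homology classes, and each of these sets is closed with empty interior. $\Box$

\section{Generic minimizers of codimension two}

\textbf{Proof of Theorem A:} By Theorem B, for a generic metric the cross-section at a conical singular point is rigid and has $d\ge3$. By Proposition 2.1 there is no such cone when $c=2$. $\Box$

\textbf{Proof of Corollary 1.2:} (i) Suppose that a regular cone of multiplicity one is a tangent cone at $p$. By Simon's theorem \cite{Si83}, $T$ is near $p$ the graph of a normal field $v$ over this cone, with $|v|/|x|+|\nabla v|\to0$ as $x\to0$. The Lipschitz constant of $v$ on small balls tends to zero. Extending $v$ by Kirszbraun's theorem shows that $p$ is conical, which Theorem A excludes.

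(ii) Suppose that $T$ is singular in the open set. Among the singular points there, choose $p$ for which the tangent cone is invariant under a space of translations of the largest dimension $k$. Write this cone as $\cC\times\R^k$, and let $\Phi$ be the given diffeomorphism.

Let $z$ be a point of the cone near the origin and off the spine. The tangent cones of $T$ at $\Phi(z)$ are invariant under $k+1$ independent translations, so $\Phi(z)$ is a regular point. Hence $\cC$ is $C^1$, and therefore smooth, away from the origin. Its support is not a plane, since $T$ would then be $C^1$ and so smooth at $p$. Also $d\ge2$, because one-dimensional minimizing cones are supported on lines. So $p$ is conical, a contradiction.

(iii) Let $\cC$ be a tangent cone at a point of density less than $2$. At each point other than the vertex, its tangent cones are products of a line with a two-dimensional minimizing cone. The latter is a union of planes, so its density is an integer less than $2$. By Allard's theorem, $\cC$ has multiplicity one and a smooth link. By (i) it is a plane, and Allard's theorem applies to $T$. $\Box$

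\section{Comments and questions}

Proposition 2.1 gives a Jacobi field of homogeneity at most $0$ that is not a translation. Theorem B needs only homogeneity less than $1$. On $\cC\times\R^k$, the products of this field with the coordinates $y_j$ are again Jacobi fields, of homogeneity at most $1$. This suggests that even a single point with such a tangent cone is non-generic. Our proof does not reach that case, because Proposition 3.3 uses that both currents are singular along the whole spine.

\textbf{Question 1.} \textit{In codimension two, can $\cC\times\R^k$, with $\cC$ regular and $k\ge1$, be a tangent cone of a minimizer for a non-meager set of metrics?}

At a branch point the tangent cone is a multiple plane, and it does not locate the singular set.

\textbf{Question 2.} \textit{Does Proposition 3.5 have an analogue for edges modelled on homogeneous multivalued harmonic functions?}

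By Theorem B, the next question governs the conical singularities of three-dimensional minimizers in high codimension.

\textbf{Question 3.} \textit{Is there a rigid, oriented, three-dimensional area-minimizing cone of codimension at least four?}

\section{Appendix: known rigid cones}

Two transverse $d$-planes in $\R^{2d}$ form a rigid cone, since each of the two great spheres has index $d$. The standard embeddings of $\mathbb CP^2$, $\mathbb HP^2$ and $\mathbb OP^2$ in $\mathbb S^7$, $\mathbb S^{13}$ and $\mathbb S^{25}$ have indices $8$, $14$ and $26$ (see the account in \cite{CLW26b}), so their cones are rigid too. Pairs of planes and the cone over $\mathbb CP^2$ are the models in Liu's constructions \cite{L22}. In particular, Proposition 2.1 fails in codimension three.

It also fails without orientability. The Veronese surface $\R P^2\subset\mathbb S^4$ has index $5$, and Carlotto, Li and Wang \cite{CLW26b} proved that this characterizes it among connected embedded minimal surfaces. Its cone is area-minimizing mod $2$, and it underlies the persistent singularities in \cite{L26}. Stationary varifolds with Veronese singularities for open sets of metrics are constructed in \cite{CLW26a}.

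\end{document}
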